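# The area law and charge screening for non-Abelian and composite-fermion quantum Hall states

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the area law for charge fluctuations in the Moore–Read, Read–Rezayi, Jack and projected Jain states on the sphere. The number variance of a disc is bounded above and below by constants times its perimeter, at every scale from the magnetic length to the system size. We also prove that these states screen large smooth external charges, satisfy the large deviation principle of a Coulomb gas, and form a uniform circular droplet in the plane. For the Moore–Read and Read–Rezayi states we obtain the Stillinger–Lovett sum rule with its exact constant, on average over scales and particle numbers. No spectral gap or decay of correlations is assumed.

## 1. Introduction

### The problem and previous results

A quantum Hall liquid is expected to screen charge like a plasma, and its number variance is expected to grow like the perimeter of the region. This area law is a theorem for integer filling [CE]. For fractional states, [ESW] records it as an expectation supported by numerics.

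Much is known for the Laughlin state, whose squared modulus is exactly a Coulomb gas:

- central limit theorems for smooth statistics [LS, BBNY] and hyperuniformity [Le] (see also [BL] on the fluid phase);
- sharp density bounds, down to large microscopic scales [LRY, Th];
- exponential clustering on thin cylinders [SW];
- a uniform spectral gap at filling 1/3 [O].

The Moore–Read [MR], Read–Rezayi [RR] and Jain [J] states are sums of exponentially many terms with cancellations, so Coulomb gas estimates do not apply to them directly. For such states screening is a hypothesis [Re, DRR, HSS]. For Moore–Read it is supported by a mapping to a two-component plasma [BGN] and by numerics. The closest rigorous result we know is that of Liang and Yao [LiY]. They use angular momentum bounds to show that compressing a Read–Rezayi liquid costs extensive energy, and they stress that screening is a separate property.

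To our knowledge, Theorems 1–4 below are new for all the fractional states considered here other than Laughlin's.

### Setting

Let σ be the normalized area measure on the unit sphere. Let Δ be the Laplacian, with eigenvalues $-\lambda_L=-L(L+1)$. We write $f_L$ for the degree-$L$ component of $f$, and $P_L$ for the Legendre polynomial. Test functions are real.

Put $s(x,y)=(1-x\cdot y)/2$. In the stereographic coordinate $z$ centred at $a$, the function $s=s(a,\cdot)=|z|^2/(1+|z|^2)$ is uniform on $[0,1]$ under σ, and
$$\Delta g(s)=(s(1-s)g')',\qquad \Delta\log(1+|z|^2)=1 .$$

A lowest Landau level state of $N$ particles at flux $Q\ge1$ is
$$\Psi=F(z_1,\dots,z_N)\prod_j(1+|z_j|^2)^{-Q/2},$$
where $F\ne0$ is a polynomial of degree at most $Q$ in each variable. Rotations act on each particle in the spin $Q/2$ representation.

**Definition.** Fix $\nu,A>0$. The state is *admissible* if the following hold.

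**(A1)** After any rotation, every monomial $\prod z_j^{m_j}$ of $F$ satisfies
$$\sum_{j\in I}m_j\ \ge\ d_{|I|}\quad\text{for all }I\subset\{1,\dots,N\},\qquad d_n:=\frac{n^2}{2\nu}-An .$$

**(A2)** $Q\le N/\nu+A$.

Condition (A1) says that Ψ vanishes to order at least $d_n$ when any $n$ particles approach a common point. It is a condition on the pattern of zeros [WW], and it is Möbius invariant. Applying it at both poles gives $2d_N\le NQ$, that is,
$$N\le\nu(Q+2A).\tag{1}$$
Admissible states therefore have $|N-\nu Q|\le2\nu A$, and $N$ and $Q$ are comparable. The constants $c,C>0$ depend only on $\nu,A$ and on any indicated parameters.

Let $\mathbb E$ be expectation under the normalized measure $|\Psi|^2d\sigma^{\otimes N}$. Define
$$X(f)=\sum_jf(x_j)-N\!\int\! f\,d\sigma,\qquad \mathcal V(f)=\int_{SO(3)}\mathbb E\,X(f\circ g)^2\,dg .$$
For rotation invariant states, which include the three families of Section 2, $\mathcal V(f)$ is simply the variance of $\sum_j f(x_j)$.

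The static structure factor is $S(L)=N^{-1}\mathbb E\sum_{i,j}P_L(x_i\cdot x_j)\ge0$, for $L\geq1$. Schur's lemma gives
$$\mathcal V(f)=N\sum_{L\ge1}S(L)\|f_L\|_{L^2}^2 .\tag{2}$$

Finally, $\mathbb E_f$ is expectation under the measure tilted by $e^{\sum f(x_j)}$, and $\rho_f$ is its one-particle density with respect to σ, of mass $N$. We set $B_f=Q-\Delta f$.

### Results

**Theorem 1 (area law).** Let Ψ be admissible.

(a) For every spherical cap Ω of angular radius $N^{-1/2}\le\theta\le\pi/2$,
$$c\,\theta\sqrt N\le\mathcal V(1_\Omega)\le C\,\theta\sqrt N .$$
For any fixed domain Ω with smooth nonempty boundary, $c_\Omega\sqrt N\le\mathcal V(1_\Omega)\le C_\Omega\sqrt N$.

(b) For smooth $f$, $\mathcal V(f)\le C\|f\|_{L^1}\|\Delta^2f\|_{L^1}$. In particular, smooth bumps have bounded variance at every scale.

(c) For $1\le K\le\sqrt N$, we have $cK^4\le N\sum_{1\le L\le K}(2L+1)S(L)\le CK^4$.

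**Theorem 2 (screening).** Let Ψ be admissible and $0<\eta<1$. Let $f$ be smooth with $\eta Q\le B_f\le Q/\eta$, and put $\Lambda=\|\nabla\Delta f\|_\infty$. Then, for smooth φ,
$$\Big|\mathbb E_fX(\varphi)-\nu\!\int\!\nabla f\cdot\nabla\varphi\,d\sigma\Big|\le C_\eta(1+\Lambda^{2/3})\|\Delta^2\varphi\|_{L^2},$$
$$\Big|\log\mathbb E e^{X(f)}-\frac\nu2\int|\nabla f|^2d\sigma\Big|\le C_\eta(1+\Lambda^{2/3})\|\Delta^2f\|_{L^2}.$$

Thus an external charge of fixed smooth shape and amplitude λ is screened with relative error $O(\lambda^{-1/3})$, uniformly in $N$, for $1\le\lambda\le cN$. Here the constants depend on the shape.

**Theorem 3 (plasma analogy and circular law).** Take a sequence of admissible states with $N\to\infty$.

(a) The empirical measure $N^{-1}\sum\delta_{x_j}$ satisfies a large deviation principle with speed $N^2/\nu$ and rate function
$$\mathcal I(\mu)=-\frac12\iint(1+\log s)\,d\mu\,d\mu=\frac12\sum_{L\ge1}\frac{\|\mu_L\|_{L^2}^2}{\lambda_L}.$$

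(b) Under the planar law proportional to $|F|^2e^{-\sum|z_j|^2}$, the empirical measure of the points $z_j\sqrt{\nu/N}$ converges in probability to the uniform measure on the unit disc.

In magnetic units the momentum is given by $q^2=2\lambda_L/Q$. The Stillinger–Lovett rule $S\sim q^2/2$ therefore reads $S(L)\sim\lambda_L/Q$.

**Theorem 4 (Stillinger–Lovett rule).** For the Read–Rezayi states (3) with fixed $k$ and $M$, put
$$\mathcal E_N=\sum_{1\le L\le\sqrt Q}\frac1L\Big|\frac{Q\,S(L)}{\lambda_L}-1\Big| .$$
Then, for every multiple $n\ge3k$ of $k$,
$$\frac1n\sum_{N=2k,3k,\dots,n-k}\mathcal E_N\le C(\log n)^{2/3}.$$

The weights $1/L$ sum to about $\frac12\log N$. So, along a set of $N$ of relative density one, the rule holds at all but a vanishing proportion of logarithmic scales.

These results concern the charge sector. We do not prove the exponential decay of all correlations that the full "generalized screening" hypothesis asserts.

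### Method

The starting point is an idea of Rougerie and Yngvason [RY, Lemma 3.2]. To produce a prescribed density profile, they add a positive smeared density of quasi-holes that completes the profile to a constant. They then match the result against an incompressibility bound.

We treat an arbitrary tilt $f$ in the same way. Quasi-holes of density $b-B_f\ge0$ complete the field $B_f$ to a constant $b$, and they preserve the pattern of zeros. This gives a sharp upper bound on the density of every tilted state. By (A2) the total mass saturates that bound, which forces a matching lower bound. An induction over scales then gives the optimal fluctuation estimates.

## 2. Admissible states

Write $V(z_I)=\prod_{i<j,\ i,j\in I}(z_i-z_j)$. The three families below are rotation invariant, so (A1) need only be checked at $z=0$.

**Read–Rezayi states.** Let $k\ge1$ and $M\ge0$ be integers, and let $N\ge 2k$ be a multiple of $k$. In the form given in [CGT],
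$$F_N=V(z)^M\sum_{(I_1,\dots,I_k)}\prod_{i=1}^kV(z_{I_i})^2,\tag{3}$$
where the sum is over ordered partitions into blocks of size $N/k$. The case $k=1$ is Laughlin's state and $k=2$ is the Moore–Read state.

The sum is positive at distinct real points, so $F_N\neq0$. Here $\nu^{-1}=M+2/k$ and $Q=N/\nu-M-2$. If $n$ particles merge, with $n_i$ of them in $I_i$, the corresponding term vanishes to order
$$M\binom n2+\sum_in_i(n_i-1)\ge\frac{n^2}{2\nu}-\Big(1+\frac M2\Big)n .$$

**Jack states** [BH]. Let $r\ge2$, with $k+1$ and $r-1$ coprime. Take the Jack polynomial with parameter $-(k+1)/(r-1)$ whose partition has parts $r\lfloor i/k\rfloor$, $0\le i<N$, where $k\mid N$.

By [FJMM], this polynomial is well defined and has least degree in an ideal stable under $\sum\partial_j$. It is therefore translation invariant. Its degree is $NQ/2$ with $Q=r(N/k-1)$, so it is rotation invariant.

Jack polynomials are triangular for the dominance order. Hence any $n$ exponents of a monomial sum to at least
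$$r\sum_{0\le i<n}\lfloor i/k\rfloor\ge \frac{rn^2}{2k}-\frac{rn}2.$$
After multiplication by $V^M$, the state is admissible with $\nu^{-1}=M+r/k$. The Gaffnian is an example.

**Jain and parton states** [J]. For $n\mid N$ and $N\geq n^2$, let $\Phi_n$ be the Slater determinant of $n$ filled Landau levels, at flux $N/n-n$. Up to a common radial factor, its orbitals are $z^\alpha\bar z^\beta$ with $0\le\alpha<N/n$ and $0\le\beta<n$. Any $j$ distinct orbitals have total angular momentum
$$\sum(\alpha-\beta)\ge \frac{j^2}{2n}-nj.$$

Angular momenta add under multiplication. Projection to the lowest Landau level preserves the angular momentum of each particle. So the projection of $\Phi_{n_1}\cdots\Phi_{n_l}$, whenever it is nonzero, is admissible with $\nu^{-1}=\sum1/n_i$ and $A=\sum n_i$. The choice $\Phi_n\Phi_1^{2p}$ gives Jain's state at $\nu=n/(2pn+1)$.

Multiplication by a polynomial of bounded degree in each variable preserves admissibility, after enlarging $Q$ and $A$. A bounded number of quasi-holes is therefore allowed.

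## 3. Incompressibility of tilted states

This section uses (A1) but not (A2). Fix a point $a$ and write $s_j=s(a,x_j)$.

**Lemma 5.** Let $f$ be smooth, $0<\tau_0\le1$ and $b>0$. Suppose that $B_f\le b$ on the cap $\{s<\tau_0\}$. Let $g\in C^2[0,1]$ be convex and nonincreasing, with $g=0$ on $[\tau_0,1]$. Then
$$\mathbb E_f\sum_j\Big(g-\frac{\Delta g}b\Big)(s_j)\le\nu b\int_0^1g\,ds+\nu Ag(0)+\frac{\nu A^2}{2b}|g'(0)| .$$

*Proof.* Put $v=f+(b-Q)\log(1+|z|^2)$. On the cap, $\Delta v=b-B_f\ge0$, so $v$ is the potential of a positive density of quasi-holes. The tilted density is proportional to
$$|F|^2e^{\sum v(z_j)}\prod_j(1-s_j)^b .$$

Condition on the set $J$ of particles in the cap and on the positions of the others. Almost surely $F$ remains a nonzero polynomial in $z_J$. Let $y_j=\log|z_j|^2$, and let $e^{U(y)}$ be the average of $|F|^2e^{\sum_Jv(z_j)}$ over the arguments of the $z_j$, $j\in J$.

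The function being averaged has a plurisubharmonic logarithm, and averaging preserves this property. A plurisubharmonic function of the moduli alone is convex in $y$. Hence $U$ is convex. It is also finite and smooth.

Let $I\subset J$. By (A1), the convex function $u\mapsto U(y+u1_I)-u\,d_{|I|}$ is bounded above as $u\to-\infty$. It is therefore nondecreasing. So the slopes $m_j:=\partial U/\partial y_j$ satisfy $\sum_Im_j\ge d_{|I|}$. Maximizing over $|I|$ gives, for all $I\subset J$ and $\xi\ge0$,
$$\sum_{j\in I}(\xi-m_j)\le\frac\nu2(\xi+A)^2 .\tag{4}$$

The conditional density of $(s_j)_{j\in J}$ is proportional to $w=e^U\prod_J(1-s_j)^b$. It satisfies
$$s_j(1-s_j)\,\partial_{s_j}w=(m_j-bs_j)w .$$
Both $w$ and this derivative are bounded, being angular averages of smooth functions on a compact manifold. Also $s(1-s)g'$ vanishes at $0$ and at $\tau_0$. Integration by parts shows that $\Delta g(s_j)+g'(s_j)(m_j-bs_j)$ has conditional mean zero. Consequently $\sum_J(bg-\Delta g)(s_j)$ has the same conditional mean as
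$$T=\sum_{j\in J}\big[b\,g(s_j)-b\,s_jg'(s_j)+m_jg'(s_j)\big].$$

Write $g(s)=\int(\tau-s)_+\,d\kappa(\tau)$, where $d\kappa=g''d\tau+|g'(1)|\delta_1\ge0$. By (4),
$$T=\int\sum_{j\in J:\,s_j<\tau}(b\tau-m_j)\,d\kappa(\tau)\le\frac\nu2\int(b\tau+A)^2d\kappa(\tau).$$
The moments of κ of orders $0,1,2$ are $|g'(0)|$, $g(0)$ and $2\int g$. Particles outside $J$ contribute nothing. Dividing by $b$ proves the lemma. ∎

We will use the heat kernel of $e^{t\Delta}$,
$$h_t(s)=\sum_{L\ge0}(2L+1)e^{-t\lambda_L}P_L(1-2s).$$
It is decreasing and convex in $s$. Indeed, termwise differentiation shows that its first and second derivatives in $1-2s$ are positive multiples of the heat kernels of $S^4$ and $S^6$. The series also shows that $h_t(0)$ and $|h_t'(0)|$ decrease in $t$. For $t\le1$ we have the standard bounds
$$h_t(0)\le C/t,\qquad |h_t'(0)|\le C/t^2,\qquad h_t(s)\ge c/t\ \text{ for }s\le t.$$

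**Proposition 6.** If $B_f\le b$ everywhere, then
$$e^{t\Delta}\rho_f\le\nu b+C/t\qquad(1/Q\le t\le1).$$

*Proof.* Since $B_f$ has mean $Q$, we have $b\ge Q$. Put $u(t)=e^{t\Delta}\rho_f(a)$. Apply Lemma 5 with $\tau_0=1$ and $g=h_t-h_t(1)$, and use (1) for the constant $h_t(1)$. This gives, for all $t>0$,
$$u(t)-\frac{u'(t)}b\le\nu b+\varepsilon(t),\qquad\varepsilon(t)=2\nu Ah_t(0)+\frac{\nu A^2}{2Q}|h_t'(0)| .$$
Since $u$ is bounded at infinity and ε is decreasing,
$$u(t)=\int_0^\infty be^{-br}\Big(u-\frac{u'}b\Big)(t+r)\,dr\le\nu b+\varepsilon(t).$$
Finally, $\varepsilon(t)\le C/t$ in the stated range. ∎

With $f=0$, this extends the incompressibility bounds of [LRY, Th], in a smoothed form on the sphere, to every state satisfying (A1).

## 4. From one-sided to two-sided bounds

Let $v=e^{t\Delta}u$, where $u$ is a nonzero positive measure on the sphere. The Li–Yau inequality [LY] states that
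$$|\nabla\log v|^2\le\partial_t\log v+1/t .$$
In particular $-\Delta h_t\le h_t/t$. Moreover, for $p>1$ and $J(t)=\int v^pd\sigma$, it gives
$$J'=-p(p-1)\int v^p|\nabla\log v|^2d\sigma\ge-(p-1)J'-p(p-1)J/t .$$
Thus $J'\ge-(p-1)J/t$, which means that
$$t^{1-1/p}\|e^{t\Delta}u\|_{L^p(\sigma)}\ \text{ is nondecreasing in }t.\tag{5}$$

From now on Ψ is admissible. Define the smoothed charge density
$$\omega_t(a)=\sum_jh_t(s(a,x_j))-N,$$
and write $\|\cdot\|_p$ for the norm $(\mathbb E\int|\cdot|^pd\sigma)^{1/p}$.

**Proposition 7.** For $1<p<\infty$ and all $t>0$,
$$t\|\omega_t\|_p\le C_p\min\{(Nt)^{1/p},e^{-t}\}.$$

*Proof.* **Step 1: excess charge.** Fix $a$ and $1/Q\le t\le1$, and put $\varphi=t\,h_t(s(a,\cdot))$. Then $-\Delta\varphi\le h_t(0)\le C/t$. For $0\le\lambda\le1$, Proposition 6 applies to $f=\lambda\varphi$ with $b=Q+C/t$. Together with (A2) it gives
$$\frac d{d\lambda}\log\mathbb Ee^{\lambda X(\varphi)}=t\big(e^{t\Delta}\rho_{\lambda\varphi}(a)-N\big)\le t(\nu Q-N)+C\le C .$$
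Hence $\mathbb Ee^{t\omega_t(a)}\le C$. The positive part of $\omega_t$ therefore satisfies
$$t\|\omega_t^+\|_p\le C_p\qquad(1/Q\le t\le1).\tag{6}$$

**Step 2: large scales.** Put $\alpha(t)=t\|\omega_t\|_p$. Since $\omega_1$ has zero integral, for $t\ge2$ we have
$$|\omega_t|\le\sup|h_{t-1}-1|\int|\omega_1|\,d\sigma\le Ce^{-2t}\int\omega_1^+d\sigma .$$
By (6), $\alpha(t)\le C_pe^{-t}$ for $t\ge2$.

**Step 3: induction over scales.** Let $K=4^p$ and $1/Q\le t\le1$. Apply (5) to the negative part $\omega_t^-=\omega_t^+-\omega_t\ge0$:
$$\|e^{t\Delta}\omega_t^-\|_p\le\frac K4\|e^{Kt\Delta}\omega_t^-\|_p\le\frac K4\big(\|\omega_t^+\|_p+\|\omega_{(K+1)t}\|_p\big).$$
Now $\omega_{2t}=e^{t\Delta}\omega_t^+-e^{t\Delta}\omega_t^-$. Multiplying by $2t$ and using (6), we obtain
$$\alpha(2t)\le C_p+\tfrac12\,\alpha((K+1)t).$$
The number $\alpha^*=\sup_{t\ge2/Q}\alpha(t)$ is finite. The last inequality and Step 2 give $\alpha^*\le C_p+\alpha^*/2$, so $\alpha^*\le2C_p$.

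**Step 4: small scales.** For $t<t_0=2/Q$, apply (5) to $\sum\delta_{x_j}$:
$$\|\omega_t+N\|_p\le(t_0/t)^{1-1/p}\|\omega_{t_0}+N\|_p\le C_pN(t_0/t)^{1-1/p}.$$
This gives $\alpha(t)\le C_p(Nt)^{1/p}$. ∎

## 5. Proof of Theorem 1

### Upper bounds

The addition formula gives
$$\|\omega_t\|_2^2=N\sum_{L\ge1}(2L+1)S(L)e^{-2t\lambda_L}.$$
Taking $t=K^{-2}$ in Proposition 7, we get for all $K\ge1$
$$N\sum_{1\le L\le K}(2L+1)S(L)\le CK^2\min(K^2,N).\tag{7}$$
This is the upper bound in (c). The other upper bounds follow by summing (2) over dyadic blocks, a familiar step for hyperuniform processes (cf. [La]).

For (b), use
$$\|f_L\|_{L^2}^2\le(2L+1)\min\big(\|f\|_{L^1}^2,\ \lambda_L^{-4}\|\Delta^2f\|_{L^1}^2\big).$$
Then
$$\mathcal V(f)\le C\sum_{K\text{ dyadic}}\min\big(K^4\|f\|_{L^1}^2,\ K^{-4}\|\Delta^2f\|_{L^1}^2\big)\le C\|f\|_{L^1}\|\Delta^2f\|_{L^1}.$$

For a cap, the bound $|P_L'(\cos\theta)|\le CL^{1/2}\theta^{-3/2}$ for $0<\theta\le\pi/2$ [Sz, Theorem 7.32.2] gives
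$$\|(1_\Omega)_L\|_{L^2}^2=(2L+1)\Big(\frac{\sin^2\theta\,P_L'(\cos\theta)}{2\lambda_L}\Big)^2\le\frac{C\theta}{L^2}.$$
By (2) and (7),
$$\mathcal V(1_\Omega)\le C\theta\sum_{K\text{ dyadic}}\min(K,N/K)\le C\theta\sqrt N .$$

For a smooth domain, every $L^2$-normalized spherical harmonic $Y$ of degree $L$ satisfies $\|\partial_nY\|_{L^2(\partial\Omega)}\le C_\Omega L$ [CHT]. Green's formula then gives $|\int_\Omega Y d\sigma|\le C_\Omega/L$. Hence $\|(1_\Omega)_L\|_{L^2}^2\le C_\Omega L^{-2}$, and the same sum applies.

### Lower bounds

We use the standard separation of the projected density [GMP]. Normalize Ψ. Let Π be the one-particle lowest Landau level projection, whose kernel satisfies $|\Pi(x,y)|^2=(Q+1)^2(1-s(x,y))^Q$. Put $T_f=\Pi f\Pi$ and $\bar X(f)=\sum_j(T_f)_j-N\int f d\sigma$. The $N+1$ terms in
$$X(f)\Psi=\bar X(f)\Psi+\sum_j(1-\Pi_j)f(x_j)\Psi$$
are mutually orthogonal. Averaging over rotations replaces each one-particle density matrix by $\Pi/(Q+1)$. Hence
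$$\mathcal V(f)=\int_{SO(3)}\|\bar X(f\circ g)\Psi\|^2dg+\mathcal V_0(f),\tag{8}$$
where
$$\mathcal V_0(f)=\frac N{Q+1}\operatorname{Tr}(T_{f^2}-T_f^2)=\frac{N(Q+1)}2\iint(f(x)-f(y))^2(1-s)^Q\,d\sigma\,d\sigma .$$

For a cap, the pairs $(x,y)\in\Omega\times\Omega^c$ at distance at most $N^{-1/2}$ have measure at least $c\,\theta N^{-3/2}$. On these pairs $(1-s)^Q\ge c$. So $\mathcal V_0(1_\Omega)\ge c\,\theta\sqrt N$. Smooth domains are handled in the same way.

Applied to spherical harmonics, (8) gives $S(L)\ge S_0(L)$, where
$$S_0(L)=1-(Q+1)\int_0^1(1-s)^QP_L(1-2s)\,ds=\frac{\lambda_L}{Q+2}+O\Big(\frac{L^4}{Q^2}\Big).\tag{9}$$
Here we used $P_L(1-2s)=1-\lambda_Ls+O(L^4s^2)$, with no error term when $L=1$. Summing over $L\le\max(1,cK)$ gives the lower bound in (c). ∎

**Remark.** For fermions, particle–hole conjugation sends $\bar X(f)$ to $-\bar X(f)$, and $\mathcal V_0$ is proportional to the particle number. By (8), for $\nu<1$ and large $N$, Theorem 1 also holds for the conjugates of admissible states. These include the anti-Pfaffian.

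## 6. Proofs of Theorems 2 and 3

### Theorem 2

Constants may depend on η. Let $D=\rho_f-N+\nu\Delta f$. It has zero integral, and it differs from $\rho_f-\nu B_f$ by a bounded constant.

For $0<\tau\le1/4$, put
$$g(s)=4\tau^{-1}(1-s/\tau)_+^3,$$
and let $\mathcal K_\tau$ be the averaging operator with kernel $g(s(x,y))$. We claim that
$$\|\mathcal K_\tau D\|_{L^1}\le C(\tau^{-1}+\Lambda\sqrt\tau).\tag{10}$$
For $\tau<1/Q$ this follows from $\|D\|_{L^1}\le CQ$.

Let $\tau\ge1/Q$ and fix $a$. By Proposition 6 with $b=Q/\eta$, the cap $\{s<\tau\}$ contains at most $CQ\tau$ particles on average. Thus $\mathbb E_f\sum|\Delta g(s_j)|\le CQ/\tau$.

Now let $b$ be the supremum of $B_f$ on this cap. Then
$$\eta Q\le b\le\mathcal K_\tau B_f(a)+C\Lambda\sqrt\tau .$$
Lemma 5 gives $\mathcal K_\tau\rho_f(a)\le\nu b+C/\tau$. Hence $\mathcal K_\tau D\le C(\tau^{-1}+\Lambda\sqrt\tau)$ pointwise. Since $\mathcal K_\tau D$ has zero integral, (10) follows.

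Because $P_L(1-2s)\ge1-\lambda_Ls$, the eigenvalue of $\mathcal K_\tau$ in degree $L$ is at least $1-\tau\lambda_L$. For $L\geq 1$, choose $\tau^{-1}=2\lambda_L+\Lambda^{2/3}$. The eigenvalue is then at least $1/2$, and (10) gives
$$\Big|\int D\varphi_L\,d\sigma\Big|\le C(L^2+\Lambda^{2/3})\|\varphi_L\|_\infty .$$
We have $\|\varphi_L\|_\infty\le\sqrt{2L+1}\,\|\varphi_L\|_{L^2}$. By Cauchy–Schwarz, $\sum_{L\ge1}L^2\|\varphi_L\|_\infty\le C\|\Delta^2\varphi\|_{L^2}$. Since
$$\int D\varphi\,d\sigma=\mathbb E_fX(\varphi)-\nu\int\nabla f\cdot\nabla\varphi\,d\sigma,$$
the first inequality follows.

For the second, integrate $\frac d{d\lambda}\log\mathbb Ee^{\lambda X(f)}=\mathbb E_{\lambda f}X(f)$ over $0\le\lambda\le1$. Each $\lambda f$ satisfies the hypothesis. ∎

### Theorem 3(a)

Write $\hat\mu$ for the empirical measure. Let ψ be smooth with $\Delta\psi<1$. Theorem 2 with $f=N\psi/\nu$ gives
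$$\frac\nu{N^2}\log\mathbb E\exp\Big(\frac{N^2}\nu\int\psi\,d(\hat\mu-\sigma)\Big)\longrightarrow\frac12\int|\nabla\psi|^2d\sigma .\tag{11}$$
We follow the Gärtner–Ellis argument. Given a probability measure μ and $t>0$, choose ψ with $1-\Delta\psi=e^{t\Delta}\mu>0$.

*Upper bound.* By Chebyshev's inequality and (11), shrinking neighbourhoods of μ have exponential decay rate at least
$$\int\psi\,d(\mu-\sigma)-\frac12\int|\nabla\psi|^2d\sigma=\sum_{L\ge1}\Big(e^{-t\lambda_L}-\frac12e^{-2t\lambda_L}\Big)\frac{\|\mu_L\|_{L^2}^2}{\lambda_L}.$$
This increases to $\mathcal I(\mu)$ as $t\downarrow0$. The space of probability measures is compact, so the upper bound follows.

*Lower bound.* Formula (11) also holds for $\psi+\epsilon\varphi$, for any smooth φ and small $|\epsilon|$. Hence, under the tilt by $N\psi/\nu$, the measure $\hat\mu$ converges in probability to $(1-\Delta\psi)\sigma=e^{t\Delta}\mu$. Undoing the tilt, every neighbourhood of $e^{t\Delta}\mu$ has decay rate at most
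$$\frac12\int|\nabla\psi|^2d\sigma=\mathcal I(e^{t\Delta}\mu)\le\mathcal I(\mu).$$
Since $e^{t\Delta}\mu\to\mu$, the lower bound follows. ∎

### Theorem 3(b)

Substitute $z=\sqrt{Q+2}\,\zeta$. Dilation preserves admissibility. The planar law becomes an admissible spherical law reweighted by $e^{-(Q+2)\sum W(\zeta_j)}$, where
$$W=|\zeta|^2-\log(1+|\zeta|^2).$$

Let $\widetilde W=\min(W,4)$, which is continuous on the sphere. Restricting to $1/3\le s\le2/3$, where $W\le2$, we find for $0\le m\le Q$
$$\int_0^1s^m(1-s)^{Q-m}e^{-(Q+2)W}ds\ge3^{-Q-1}e^{-2(Q+2)}\ge e^{-4(Q+2)} .$$
Replacing $W$ by $\widetilde W$ therefore at most doubles this integral. Monomials are orthogonal for both weights. So the law with $W$ is at most $2^N$ times the law with $\widetilde W$.

By (a) and Varadhan's lemma, the latter law concentrates at speed $N^2$ on the minimizer of the strictly convex functional $\mathcal I(\mu)+\int\widetilde Wd\mu$. For μ uniform on the unit disc, the first variation is, up to a constant,
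$$\log(1+|\zeta|^2)-\int\log|\zeta-\zeta'|^2d\mu(\zeta')+\widetilde W(\zeta).$$
This equals 1 on the disc. Outside it equals
$$\min\big(|\zeta|^2-\log|\zeta|^2,\ 4+\log(1+|\zeta|^{-2})\big)\ge1.$$
So μ is the minimizer. Since $Q+2\sim N/\nu$, the claim follows. ∎

## 7. Proof of Theorem 4

We show that the projected electrostatic potential is bounded in $L^1$ on average over $N$, and then interpolate with Proposition 7. For the use of potential bounds in Coulomb gases, cf. [CH].

Write $F_N=\sum_m c_mz^m$, and put
$$\beta_Q(j)=\int_0^1s^j(1-s)^{Q-j}ds,\qquad Z_N=\int|\Psi|^2d\sigma^{\otimes N}=\sum_m|c_m|^2\prod_j\beta_Q(m_j).$$
As in Kostlan's description of the Ginibre ensemble, the $s_j$ can be sampled in two stages. First choose $m$ with probability proportional to its term in $Z_N$. Then take the $s_j$ independent, with laws $\mathrm{Beta}(m_j+1,Q-m_j+1)$. By rotation invariance, each $m_j$ is uniform on $\{0,\dots,Q\}$.

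Let
$$G=1+\log s=-\sum_{L\ge1}\frac{2L+1}{\lambda_L}P_L(1-2s),\qquad H=X(G),\qquad \bar H=\mathbb E[H\mid m].$$
Both $H$ and $\bar H$ have mean zero.

**Step 1: reduction to $\mathbb E|\bar H|$.** The operator $T_G$ is diagonal in the monomial basis, so $\mathbb E\operatorname{Var}(H\mid m)=\mathcal V_0(G)$. Therefore
$$\mathbb E\bar H^2=N\sum_{L\ge1}\frac{2L+1}{\lambda_L^2}\big(S(L)-S_0(L)\big),$$
and all the terms are nonnegative. By (9), $|QS_0(L)/\lambda_L-1|\le CL^2/Q$. It follows that $\mathcal E_N\le C+C\,\mathbb E\bar H^2$.

As a function of the pole $a$, $H$ has zero integral and satisfies $\partial_te^{t\Delta}H=\omega_t$. For functions $u$ of zero integral, the Littlewood–Paley–Stein inequality [St, Chapter IV] states that
$$\|u\|_{L^4}\le C\Big\|\Big(\int_0^\infty t\,|\partial_te^{t\Delta}u|^2dt\Big)^{1/2}\Big\|_{L^4}.$$
Combining it with rotation invariance, Minkowski's inequality and Proposition 7, we get
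$$(\mathbb E\bar H^4)^{1/2}\le(\mathbb EH^4)^{1/2}\le C\int_0^\infty t\|\omega_t\|_4^2\,dt\le C\log N .$$
Hölder's inequality gives $\mathbb E\bar H^2\le(\mathbb E|\bar H|)^{2/3}(\mathbb E\bar H^4)^{1/3}$. Hence
$$\mathcal E_N\le C+C\big(\mathbb E|\bar H|\,\log N\big)^{2/3}.\tag{12}$$

**Step 2: an exponential moment.** Let $R=k/\nu=kM+2$ and $\gamma_N=N^{-kR/2}\,\mathbb Ee^{RH}$. We claim that
$$\sum_{N=2k,3k,\dots,n-k}\log\gamma_N\le Cn.\tag{13}$$

By (3), the coefficient of $w_1^0w_2^M\cdots w_k^{(k-1)M}$ in $F_{N+k}(w,z)$ is $\pm k!\prod_jz_j^R\,F_N(z)$. Indeed, $V(w)^M$ already has the required degree, so we may set $w=0$ in the remaining factors. Only the partitions that place the $w_i$ in distinct blocks then survive.

In these monomials the exponents of the $w_i$ are below $R$, and those of the $z_j$ are at least $R$. So the $\binom{N+k}k$ choices of which variables serve as $w$ give disjoint sets of monomials. The flux of $F_{N+k}$ is $Q+R$. Hence
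$$Z_{N+k}\ge\binom{N+k}k\Big(\prod_{i=0}^{k-1}\beta_{Q+R}(iM)\Big)Z_N\,\mathbb E\prod_js_j^R .$$
Since $\beta_Q(j)\ge(Q+1)^{-1-j}$, this gives
$$\log\mathbb Ee^{RH}\le\log\frac{Z_{N+k}}{Z_N}+RN+M\binom k2\log N+C.\tag{14}$$

To bound $Z_n$, take any $l$ points and consider the matrix with entries
$$\binom{l-1}i^{1/2}z_j^i(1+|z_j|^2)^{-(l-1)/2},\qquad 0\le i<l,\quad 1\le j\le l.$$
Its columns are unit vectors. Hadamard's inequality and Stirling's formula give
$$\prod_{i<j\le l}s(x_i,x_j)\le\prod_{i=0}^{l-1}\binom{l-1}i^{-1}=\exp\Big(-\frac{l^2}2+\frac l2\log l+O(l)\Big).$$
Apply this with $l=n$ and $l=n/k$ to each of the at most $k^n$ terms in (3). The result is
$$\log Z_n\le-\frac{n^2}{2\nu}+\frac{M+2}2\,n\log n+Cn .$$

Now sum (14) over $N$. Since $\sum RN=n^2/(2\nu)+O(n)$, the quadratic terms cancel, and
$$\sum_N\log\mathbb Ee^{RH}\le\Big(\frac{M+2}2+\frac{M(k-1)}2\Big)n\log n+Cn=\frac R2\,n\log n+Cn .$$
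Also $\sum_N\frac{kR}2\log N=\frac R2\,n\log n+O(n)$. This proves (13).

**Step 3: removing the conditional fluctuations.** Put
$$Y=\log\big(N^{-kR/2}\,\mathbb E[e^{RH}\mid m]\big),$$
so that $\mathbb Ee^Y=\gamma_N$. For the Beta law,
$$\mathbb E[s_j^R\mid m]=\prod_{i=0}^{R-1}\frac{m_j+1+i}{Q+2+i},\qquad\mathbb E[\log s_j\mid m]=\frac{\Gamma'}\Gamma(m_j+1)-\frac{\Gamma'}\Gamma(Q+2).$$
We have $(\Gamma'/\Gamma)(x)=\log x-\frac1{2x}+O(x^{-2})$ and $kR=\nu R^2$. With $\Theta=\sum_j(m_j+1)^{-1}$, it follows that
$$Y-R\bar H=\frac{R^2}2(\Theta-\nu\log N)+O\Big(1+\sum_j(m_j+1)^{-2}\Big).$$
Each $m_j$ is uniform. So the error term has bounded mean, and $\mathbb E\Theta=\nu\log N+O(1)$.

Inequality (4) also holds for the exponents of a monomial, directly from (A1). It gives the deterministic bound
$$\Theta=\int_0^\infty\sum_j(\xi-m_j)_+\frac{2\,d\xi}{(\xi+1)^3}\le\int_0^N\frac{\nu(\xi+A)^2}{(\xi+1)^3}d\xi+\int_N^\infty\frac{2N\xi}{(\xi+1)^3}d\xi\le\nu\log N+C .$$
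Together with the value of $\mathbb E\Theta$, this gives $\mathbb E|\Theta-\nu\log N|\le C$. Thus $\mathbb E|Y-R\bar H|\le C$.

In particular $\mathbb EY\ge-C$. Jensen's inequality gives $\gamma_N\ge e^{-C}$ and $\mathbb EY^+\le\log(1+\gamma_N)$. Therefore
$$R\,\mathbb E|\bar H|\le2\,\mathbb EY^+-\mathbb EY+C\le2\log\gamma_N+C .$$
By (13), $\sum_N\mathbb E|\bar H|\le Cn$. Averaging (12) and using the concavity of $x^{2/3}$ completes the proof. ∎

## References

- [BBNY] R. Bauerschmidt, P. Bourgade, M. Nikula, H.-T. Yau, *The two-dimensional Coulomb plasma: quasi-free approximation and central limit theorem*, arXiv:1609.08582.
- [BGN] P. Bonderson, V. Gurarie, C. Nayak, Phys. Rev. B 83 (2011), 075303.
- [BH] B. A. Bernevig, F. D. M. Haldane, Phys. Rev. Lett. 100 (2008), 246802.
- [BL] J. Boursier, T. Leblé, *Existence of a fluid phase for the two-dimensional one-component plasma*, arXiv:2611.17174.
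- [CE] L. Charles, B. Estienne, *Entanglement entropy and Berezin–Toeplitz operators*, Commun. Math. Phys. 376 (2020).
- [CGT] A. Cappelli, L. Georgiev, I. Todorov, Nucl. Phys. B 599 (2001), 499.
- [CH] A. Cohen, F. Hernández, *A simple bound on fluctuations in the 3D Coulomb gas*, arXiv:2510.27129.
- [CHT] H. Christianson, A. Hassell, J. Toth, *Exterior mass estimates and L² restriction bounds for Neumann data along hypersurfaces*, IMRN (2015).
- [DRR] J. Dubail, N. Read, E. Rezayi, *Edge state inner products and real-space entanglement spectrum of trial quantum Hall states*, arXiv:1207.7119.
- [ESW] B. Estienne, J.-M. Stéphan, W. Witczak-Krempa, *Cornering the universal shape of fluctuations*, arXiv:2102.06223.
- [FJMM] B. Feigin, M. Jimbo, T. Miwa, E. Mukhin, *A differential ideal of symmetric polynomials generated by Jack polynomials at β = −(r−1)/(k+1)*, IMRN (2002).
- [GMP] S. Girvin, A. MacDonald, P. Platzman, Phys. Rev. B 33 (1986), 2481.
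- [HSS] G. Henderson, G. Sreejith, S. Simon, *Conformal field theory approach to parton fractional quantum Hall trial wave functions*, arXiv:2309.11910.
- [J] J. K. Jain, Phys. Rev. Lett. 63 (1989), 199; Phys. Rev. B 40 (1989), 8079.
- [La] R. Lachièze-Rey, *From smooth to discontinuous kernels: a variance transfer principle for hyperuniform processes*, arXiv:2606.22940.
- [Le] T. Leblé, *The two-dimensional one-component plasma is hyperuniform*, arXiv:2104.05109.
- [LiY] B. Liang, H. Yao, *Microscopic organization of fractional Chern and quantum Hall fluids*, arXiv:2612.12659.
- [LRY] E. Lieb, N. Rougerie, J. Yngvason, *Local incompressibility estimates for the Laughlin phase*, Commun. Math. Phys. 365 (2019), 431.
- [LS] T. Leblé, S. Serfaty, *Fluctuations of two-dimensional Coulomb gases*, arXiv:1609.08088.
- [LY] P. Li, S.-T. Yau, *On the parabolic kernel of the Schrödinger operator*, Acta Math. 156 (1986).
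- [MR] G. Moore, N. Read, Nucl. Phys. B 360 (1991), 362.
- [O] OpenAI, *A Fock-space inequality and the Laughlin spectral gap*, preprint (2026). See also M. Scheer, E. Khalaf, arXiv:2610.18854.
- [Re] N. Read, Phys. Rev. B 79 (2009), 045308.
- [RR] N. Read, E. Rezayi, Phys. Rev. B 59 (1999), 8084.
- [RY] N. Rougerie, J. Yngvason, *The Laughlin liquid in an external potential*, Lett. Math. Phys. 108 (2018).
- [St] E. M. Stein, *Topics in Harmonic Analysis Related to the Littlewood–Paley Theory*, Princeton, 1970.
- [SW] S. Schraven, S. Warzel, *Fractional quantum Hall states: infinite matrix product representation and its implications*, arXiv:2601.12165.
- [Sz] G. Szegő, *Orthogonal Polynomials*, 4th ed., AMS, 1975.
- [Th] E. Thoma, *Overcrowding and separation estimates for the Coulomb gas*, arXiv:2210.05902.
- [WW] X.-G. Wen, Z. Wang, Phys. Rev. B 77 (2008), 235108.
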